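\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BD}{\mathbb D}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\FH}{\mathfrak H}
\newcommand{\FL}{\mathfrak L}
\newcommand{\Mst}{\mathfrak M}
\newcommand{\Msp}{\mathcal M}
\newcommand{\Bet}{\mathrm B}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\JH}{\mathtt{JH}}
\newcommand{\Hit}{\mathtt h}
\newcommand{\HO}{\mathbf H}
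\newcommand{\IC}{\mathcal{IC}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal H}
\newcommand{\pt}{{}^{\mathfrak p}\tau}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}

\title{The stacky P=W identity for smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a P=W identity relating the Betti and Dolbeault moduli stacks of any smooth complex projective variety, for any reductive group. It holds in Borel--Moore homology, in cohomology and in intersection cohomology, both for the stacks and for their coarse moduli spaces. Besides the three filtrations of Davison's PS=WS conjecture, it involves the weight filtration on the Dolbeault side. We deduce that the PS=WS identity holds exactly when the Borel--Moore homology of the Dolbeault stack is pure. It therefore holds for curves of every genus, in every rank. We give a surface for which it fails in rank two.
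\end{abstract}

\tableofcontents

\section{Introduction}
This paper is about the stacky P=W conjecture, or PS=WS conjecture, which Davison formulated for $\GL_r$ on a curve and proved in genus zero and one \cite{Da}. We prove an identity of this kind with no restriction on the genus, on the dimension of the variety, or on the reductive group. In this generality the homology of the Dolbeault stack need not be pure, and its impurity enters the identity as a correction term.

\subsection{P=W for moduli schemes}
Let $X$ be a smooth connected complex projective variety of positive dimension, and let $G$ be a complex reductive group. Write $\Mst^{\Bet}$ for the stack of representations $\pi_1(X)\to G$, and $\Mst^{\Dol}$ for the stack of semistable $G$-Higgs bundles on $X$ with vanishing rational Chern classes. Each has a good moduli space $\JH\colon\Mst\to\Msp$. Nonabelian Hodge theory gives a homeomorphism $\Msp^{\Bet}\cong\Msp^{\Dol}$, and the Hitchin map $\Hit$ is a proper morphism from $\Msp^{\Dol}$ to an affine space $\Lambda$ \cite{Si94}.

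The P=W conjecture \cite{dCHM} concerns the smooth, twisted versions of these spaces for $\GL_r$ on a curve. It says that the Betti weight filtration is the perverse filtration of $\Hit$ with its indices doubled. It was proved in \cite{MS,HMMS,MSY}, and Su \cite{Su} has proved it for connected reductive groups on punctured curves with generic local monodromy. The version for the intersection cohomology of the singular spaces is the PI=WI conjecture \cite{dCM}, whose first cases were proved in \cite{FM}. The bibliography of \cite{HS} lists a paper of Fu on PI=WI for connected reductive groups; we have not seen it and do not use it. In higher dimension, varieties with nilpotent fundamental group are studied in \cite{Nil}.

\subsection{P=W for moduli stacks}
On either side, let $\CF$ be one of the complexes
\begin{equation}\label{six}
\JH_*\BD\BQ_{\Mst},\quad \JH_*\BQ_{\Mst},\quad \JH_*\IC_{\Mst},\quad \BD\BQ_{\Msp},\quad \BQ_{\Msp},\quad \IC_{\Msp},
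\end{equation}
and write $\HO^n_{\Bet}$ or $\HO^n_{\Dol}$ for $\HO^n(\Msp,\CF)$. The first choice gives the Borel--Moore homology $\HO^{\mathrm{BM}}_{-n}(\Mst,\BQ)$. The two groups carry weight filtrations $W^{\Bet}$ and $W^{\Dol}$. Each carries the \emph{less perverse filtration} $\FL$, and $\HO^n_{\Dol}$ also carries the \emph{perverse filtration} $\FH$:
\[
\FL^j=\im\HO^n(\Msp,\pt^{\le j}\CF),\qquad
\FH^i=\im\HO^n(\Lambda,\pt^{\le i}\Hit_*\CF).
\]
By Stein factorisation, every proper morphism from $\Msp^{\Dol}$ to an affine variety defines the same $\FH$.

For Borel--Moore homology, with $X$ a curve and $G=\GL_r$, the PS=WS conjecture \cite[Conj.~B]{Da} asks for a natural isomorphism $\Upsilon\colon\HO^n_{\Bet}\to\HO^n_{\Dol}$ which respects $\FL$ and satisfies\footnote{We give $\Gr^{\FL}_j$ the induced filtrations. The index on the right is $i-j$ in \cite{Da}, which corresponds to measuring perversity on $\pH^j(\CF)$ instead of $\pH^j(\CF)[-j]$. The shift and twist by the virtual dimension used there add the same even integer to all indices, and change none of our identities.}
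\begin{equation}\label{PSWS}
\Upsilon\big(W^{\Bet}_{2i-j}\Gr^{\FL}_j\HO^n_{\Bet}\big)=\FH^i\Gr^{\FL}_j\HO^n_{\Dol}.
\end{equation}
Davison proves this in genus at most one \cite[Thm.~A]{Da}. In higher genus an isomorphism was constructed with Hall algebras in \cite{DHSM}, and through the Hodge moduli stack in \cite{He}. For the first of these, the conjecture is equivalent to PI=WI \cite[Thm.~6.1]{Da}. That equivalence rests on the 2-Calabi--Yau property, and on the resulting purity of $\JH_*\BD\BQ_{\Mst}$.

\subsection{The PS=WS theorem}
Our main theorem needs neither property.

\begin{thmx}\label{ThmA}
For every $X$, every $G$, every complex in \eqref{six} and every $n$, there is a canonical isomorphism $\Upsilon\colon\HO^n_{\Bet}\to\HO^n_{\Dol}$ respecting $\FL$. Identify the two groups by $\Upsilon$. Then there is a decomposition $\HO^n=\bigoplus\HO^n_{i,j,v,w}$ which simultaneously splits the four filtrations $\FH^i$, $\FL^j$, $W^{\Dol}_v$, $W^{\Bet}_w$, and in which $\HO^n_{i,j,v,w}=0$ unless
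\begin{equation}\label{main}
2i+(v-n)=w+j.
\end{equation}
In particular, for every integer $m$,
\[
\sum_{2i+v-n\le m}\FH^i\cap W^{\Dol}_v=\sum_{w+j\le m}W^{\Bet}_w\cap\FL^j .
\]
\end{thmx}

The term $v-n$ measures the impurity of the Dolbeault side. It is the only obstruction to \eqref{PSWS}, and it does occur.

\begin{thmx}\label{ThmB}
Consider the Borel--Moore homology of the stacks.
\begin{enumerate}
\item If $\HO^n_{\Dol}$ is pure of weight $n$, then $\Upsilon$ satisfies \eqref{PSWS}, and also the stronger identity
\[
\FH^i=\sum_j\Upsilon\big(W^{\Bet}_{2i-j}\cap\FL^j\big).
\]
Otherwise no isomorphism respecting $\FL$ satisfies \eqref{PSWS}.
\item The PS=WS conjecture holds in every genus and every rank.
\item There is a smooth projective surface for which \eqref{PSWS} fails with $G=\GL_2$.
\end{enumerate}
\end{thmx}

The new content lies in the impure cases of Theorem \ref{ThmA}. These include the homology of the stacks in higher dimension, and also ordinary cohomology, for which we make no purity assumption even on a curve. We claim no priority for PI=WI on curves, which is the last case of \eqref{six}, or for its consequence Theorem \ref{ThmB}(2).

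\subsection{The method and its sources}
In \S\ref{Betti} we show that the Betti weights grade the complex $\Hit_*\CF$ itself, functorially in $\CF$. The reason is that a valuation at infinity on the character variety determines a direction in the Hitchin base. This principle was proposed by Katzarkov, Noll, Pandit and Simpson \cite{KNPS}; see also \cite{CH}. The analysis behind it is that of Simpson \cite{Si92}, Mochizuki \cite{Mo} and Sagman--Smillie \cite{SS}, and we prove the version we need in the appendix. Lemma \ref{unique} is an elementary form of the uniqueness of harmonic maps to buildings, for which see \cite{DM}.

In \S\ref{Dolb} we compute the grading for pure coefficients. We use a Hodge-theoretic version of Ng\^o's freeness argument \cite{Ngo}, the contraction operators of \cite{CL}, and the intersection forms of \cite{dCMi}. In \S\ref{final} we pass to mixed coefficients, and then to stacks. As in \cite{He}, the isomorphism $\Upsilon$ comes from Simpson's Hodge moduli stack. No earlier case of P=W is used.

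\subsection{Conventions}
Functors are derived. We normalise $\IC$ to be the constant sheaf in degree zero on a dense open set. We use Saito's mixed Hodge modules \cite{Sa}, with the $\infty$-categorical six operations and the extension to stacks of \cite{Tu}. A complex has weights $\le\nu$ if each $\pH^j$ has weights $\le\nu+j$, and similarly for weights $>\nu$. Resolutions of singularities are the functorial ones \cite{Ko,Te}. They commute with smooth morphisms and with local analytic isomorphisms, so group actions and vector fields lift to them.

\section{Background from nonabelian Hodge theory}
\subsection{The Hodge moduli stack}
We recall the following from \cite{Si94} and \cite[\S4]{Si97}. The stack $\Mst^{\Hod}\to\BA^1$ of semistable $G$-bundles with $\lambda$-connection and vanishing rational Chern classes is the quotient of a quasiprojective scheme by $G$, and has a good moduli space $\Msp^{\Hod}$. Its fibre over $0$ is $\Mst^{\Dol}$. Its fibre over $1$ is analytically isomorphic to $\Mst^{\Bet}$. A point $x\in\Msp^{\Dol}$ is represented by a harmonic bundle with operators $D',D''$, and $s_x(\lambda)=D''+\lambda D'$ is a holomorphic \emph{preferred section} of $\Msp^{\Hod}\to\BA^1$. The map $(x,\lambda)\mapsto s_x(\lambda)$ is continuous, and $x\mapsto s_x(1)$ is the nonabelian Hodge homeomorphism.

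\begin{lemma}\label{product}
Fix $x$ and $\lambda_0$. There are a reductive group $H$ and an $H$-stable cone $Q$ in a representation of $H$ with the following property. Over analytic neighbourhoods of $s_x(\lambda_0)$ and $(0,\lambda_0)$ in their good moduli spaces, $\Mst^{\Hod}$ and $[Q/H]\times\BA^1$ are isomorphic over $\BA^1$, and $s_x$ corresponds to $0\times\BA^1$.
\end{lemma}
\begin{proof}
This is an equivariant form of \cite[Thm.~9.1]{Si97}. Let $H$ be the automorphism group of the harmonic bundle, and let $A^\bullet$ be the smooth forms with values in its adjoint bundle. The deformations of $s_x(\lambda_0)$, with $\lambda$ allowed to vary, are controlled by the first of the dg Lie algebras
\[
(A^\bullet,D''+\lambda D')\longleftarrow(\ker D',D'')\longrightarrow(\HO^\bullet(A^\bullet,D'),0).
\]
Both arrows are $H$-equivariant, and are quasi-isomorphisms by the $D'D''$-lemma \cite[\S2]{Si92}. The preferred section is the Maurer--Cartan element $0$. Put $Q=\{a\in\HO^1:[a,a]=0\}$, and let $U$ be a Luna slice at $s_x(\lambda_0)$. Equivariant miniversal deformations are unique \cite{Rim}. So there is a formal $H$-equivariant isomorphism $Q\times\BA^1\to U$ over $\BA^1$, whose restriction to $0\times\BA^1$ projects to $s_x$.

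The conditions that a map land in $U$, commute with $\lambda$, and restrict in this way are analytic equations. By equivariant Artin approximation \cite{BM} they have a convergent equivariant solution which agrees with the formal one to first order. It induces a surjection between isomorphic complete Noetherian local rings, so it is an isomorphism of germs. An equivariant germ is a combination of polynomial covariants with invariant analytic coefficients. Hence the isomorphism and its inverse extend to saturated neighbourhoods, and Luna's slice theorem finishes the proof.
\end{proof}

\subsection{Bialgebraic subsets}
From here to the end of \S\ref{mixed_sec}, fix a smooth projective curve $C$ and a rank $r$. Let $M$ be the coarse moduli space for $(C,\GL_r)$. We regard it as one topological space with two reduced algebraic structures $M^{\Bet}$ and $M^{\Dol}$. The Hitchin map
\[
\Hit\colon M^{\Dol}\to\Lambda=\bigoplus_{k=1}^r\HO^0(C,\omega_C^{\otimes k})
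\]
is projective, and is equivariant for the action of $\BC^*$ scaling the Higgs field.

\begin{lemma}\label{eta}
There is a class $\eta\in\HO^2(M,\BQ)$ which is ample on $M^{\Dol}$ and spans a Hodge substructure $\BQ(-2)$ of $\HO^2(M^{\Bet},\BQ)$.
\end{lemma}
\begin{proof}
The GIT polarisation of the Hodge moduli space is a determinant of cohomology $\det\RG(C,\mathcal E\otimes u)$, where $\mathcal E$ is the universal bundle and $u\in K(C)$ has $\chi(u)=0$. Its classes at $\lambda=0$ and $\lambda=1$ correspond under the homeomorphism; call this class $\eta$. By Grothendieck--Riemann--Roch, $\JH^*\eta$ is a rational multiple of $\int_C\mathrm{ch}_2(\mathcal E)$. On the Betti stack this class has type $(2,2)$ \cite{Sh}. Finally $\JH^*$ is injective on $\HO^2$. Indeed, by Lemma \ref{product} the stalks of $\JH_*\BQ$ are of the form $\HO^\bullet(\mathrm BH,\BQ)$, which is $\BQ$ in degree zero and vanishes in degree one.
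\end{proof}

The ranks $r_k$ and the multiplicities of the distinct stable summands divide $M$ into finitely many strata. Each stratum is smooth and locally closed for both structures. It is a free finite quotient of the open set $N^\circ$ of tuples of distinct stable objects in $N=\prod_k\Msp(C,\GL_{r_k})$, and the direct sum map $N\to M$ is finite. The strata are hyperk\"ahler, with Dolbeault complex structure $I$ and Betti complex structure $J$. The $I$-holomorphic symplectic form $\sigma$ has $\BC^*$-weight one, and extends holomorphically to the resolution $\tilde N$ of $N^{\Dol}$ \cite{Ti}. By Cartan's formula it is exact on $\tilde N$. So it pulls back to zero on every projective manifold mapping to $\tilde N$. It follows that \emph{the fibres of $\Hit$ meet each stratum in isotropic subvarieties}.

Call $T\subset M$ \emph{bialgebraic} if it is Zariski closed for both structures.

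\begin{lemma}\label{bialg}
Let $T$ be bialgebraic. There is a dense subset $T^\circ\subset T$, Zariski open for both structures, whose connected components are hyperk\"ahler submanifolds of strata. It is $\BC^*$-stable if $T$ is. The irreducible components of $T$ are the same for both structures, and have even dimension. The fibres of $\Hit|_T$ have dimension at most $\frac12\dim T$.
\end{lemma}
\begin{proof}
Intersect $T$ with a stratum. For either structure, the smooth locus of the intersection is the set of points near which it is a $C^\infty$ submanifold. Its tangent spaces are stable under $I$ and $J$, so it is hyperk\"ahler. Let $T^\circ$ be the union of the interiors in $T$ of these smooth loci. The irreducible components of $T$ are the closures of the connected components of $T^\circ$. The fibres of $\Hit|_{T^\circ}$ are isotropic for a symplectic form, and the last claim follows by induction applied to $T\setminus T^\circ$.
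\end{proof}

In particular, a proper bialgebraic subset of an irreducible one has codimension at least two.

Let $T$ be irreducible, bialgebraic and $\BC^*$-stable. A \emph{cover} of $T$ is the normalisation $q\colon Z\to T$ of $T$ in a connected finite \'etale cover $Z^\circ\to T^\circ$ which lifts to $N^\circ$. This makes sense for both algebraic structures. The two results have the same topological space, because a point of $Z$ over $t$ is a compatible choice of connected components of the preimages in $Z^\circ$ of the neighbourhoods of $t$.

\begin{lemma}\label{cover}
The variety $Z^{\Dol}$ has symplectic singularities. In particular its singularities are canonical and rational.
\end{lemma}
\begin{proof}
The complement of $Z^\circ$ has codimension at least two, so $\sigma$ extends to a symplectic form on the smooth locus. By normality $Z^\circ\to N$ extends to $Z$. For a resolution $\tilde Z$, the rational map $\tilde Z\dashrightarrow\tilde N$ is defined in codimension one, since $\tilde N\to N$ is proper. So $\sigma$ extends to $\tilde Z$. The second statement is \cite[Prop.~1.3]{Be}.
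\end{proof}

\subsection{Paired complexes}
Suppose that a complex on $M$ is constructible for both structures. Then its support $T$ is bialgebraic, and so is the complement in $T$ of the largest open subset of $T^\circ$ on which it is locally constant. Perverse truncation is obtained by gluing ordinary truncation on this open set with perverse truncation on the complement \cite[\S1.4]{BBD}. By induction on $\dim T$, the perverse truncations of the complex are the same for both structures. The same holds for intermediate extensions, and so for simple constituents.

\begin{definition}
A \emph{paired complex} $\CF$ consists of bounded below complexes of mixed Hodge modules on $M^{\Bet}$ and $M^{\Dol}$, with an isomorphism of the underlying complexes of sheaves. We require that each $\pH^j(\CF)$ be constructible for a $\BC^*$-stable stratification of $M^{\Dol}$, and that its simple constituents come from local systems whose monodromy preserves a lattice. A morphism is a pair of morphisms with the same underlying morphism of sheaves.

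We call $\CF$ \emph{admissible} if for each $\nu\in\BZ$ there is a morphism of paired complexes $\CF_{\le\nu}\to\CF$ whose source has weights $\le\nu$ and whose cone has weights $>\nu$, on both sides.
\end{definition}

\begin{lemma}\label{trunc}
If $\CF$ is admissible, then so are $\pt^{\le j}\CF$ and $\pt^{>j}\CF$, and the two weight filtrations on $\pH^j(\CF)$ agree.
\end{lemma}
\begin{proof}
Apply either truncation to $\CF_{\le\nu}\to\CF$. Each perverse cohomology module of the new cone is an extension of subquotients of the corresponding module of the old cone, so the new cone has weights $>\nu$. On both sides, $W_{\nu+j}\pH^j(\CF)$ is the image of $\pH^j(\CF_{\le\nu})$.
\end{proof}

\section{The Betti side}\label{Betti}
\subsection{Harmonic norms}
Let $V$ be a finite-dimensional representation of $\pi_1(C)$ over a field of characteristic zero with a nonarchimedean absolute value. A \emph{harmonic norm} on $V$ is an equivariant family of ultrametric norms $|\cdot|_z$, indexed by the points $z$ of the universal cover $\tilde C$ outside the preimage of a finite subset of $C$, such that:
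\begin{itemize}
\item near each such point there are a basis $e_k$ of $V$ and harmonic functions $u_k$ with $|\sum a_ke_k|_z=\max_k|a_k|e^{u_k(z)}$;
\item the norms are uniformly equivalent for $z$ in any relatively compact subset of $\tilde C$.
\end{itemize}
Harmonic norms pass to exterior powers and to extensions of the valued field. Recall that a bounded subharmonic function extends subharmonically across a puncture.

\begin{lemma}\label{unique}
Let $V$ and $V'$ have the same character and carry harmonic norms. Choose bases as above near a common point $z_0$. Then the multisets of germs $\{du_k\}$ and $\{du'_k\}$ are equal.
\end{lemma}
\begin{proof}
Let $V_1\subset V$ be a subrepresentation, and let $\omega$ generate $\det V_1$. The function $\psi(z)=\log|\omega|_z$ is locally a maximum of harmonic functions, so it extends to a subharmonic function on $\tilde C$. Deck transformations change it by constants. Thus $dd^c\psi$ is an exact positive current on $C$, and so $\psi$ is harmonic.

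At a given point, choose a Pl\"ucker coordinate $\omega_A$ which attains the maximum. The harmonic function $\psi-\log|\omega_A|-\sum_{k\in A}u_k$ is nonnegative and vanishes at that point, so it vanishes nearby. Now $V_1$ has a basis $e_k+\sum_{l\notin A}a_{kl}e_l$, for $k\in A$, in which each $a_{kl}$ is, up to sign, a Pl\"ucker coordinate divided by $\omega_A$. Hence $|a_{kl}|e^{u_l}\le e^{u_k}$ nearby. Replacing $e_k$ by these vectors gives a diagonalising basis with the same functions $u_k$. So $V_1$ and $V/V_1$ inherit harmonic norms, and the $u_k$ are distributed between them. Since $V$ and $V'$ have the same composition factors, we may assume that there is an equivariant isomorphism $\phi\colon V\to V'$.

For each $m$ the function $\log\|\wedge^m\phi\|_z$ is subharmonic and descends to $C$, so it is constant. Perform Gaussian elimination on $\phi$ at $z_0$, always pivoting on an entry whose size $|\phi_{lk}|e^{u'_l-u_k}$ is largest. The row and column operations are isometries at $z_0$. After reordering the two original bases, the leading $m\times m$ minor therefore attains $\|\wedge^m\phi\|_{z_0}$ for every $m$. By the maximum principle $\sum_{k\le m}(u'_k-u_k)$ is constant near $z_0$. Hence $du_m=du'_m$ for all $m$.
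\end{proof}

\subsection{Directions at infinity}
For $b=(b_k)\in\Lambda$ put $|b|=\max_k\|b_k\|^{1/k}$, and let $S=\{|b|=1\}$. Put $R=|\Hit|$, a proper function on $M$. Let $\mathfrak U$ be the set of ultrafilters on the set $M$ along which $R\to\infty$. It is compact in the Stone topology. The limit along $x$ of a function with values in a compact Hausdorff space depends continuously on $x\in\mathfrak U$. In particular this holds for the \emph{direction}
\[
b_x=\lim\nolimits_x R^{-1}\cdot\Hit\in S .
\]
Choose trace functions $t_1,\dots,t_s$ generating $\mathcal O(M^{\Bet})$, and put $\|t\|=\max(1,|t_1|,\dots,|t_s|)$. For $f\in\mathcal O(M^{\Bet})$ set
\[
v_x(f)=\lim\nolimits_x\frac{\log|f|}{\log\|t\|}\in[-\infty,\infty).
\]

\begin{proposition}\label{direction}
If $v_x=v_{x'}$, then $b_x=b_{x'}$.
\end{proposition}
\begin{proof}
For a function $a\colon M\to\BC$ put $|a|_x=\lim_x|a|^{1/R}$. The functions with $|a|_x<\infty$, modulo those with $|a|_x=0$, form a nonarchimedean valued field $\Bbbk_x$.

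Choose a harmonic bundle representing each point of $M$, with a unitary frame at a base point. Simpson's main estimate \cite[Lem.~2.7]{Si92}, \cite[\S2]{Mo} bounds the Higgs field by $O(R+1)$. So parallel transport along a path of bounded length has norm $e^{O(R+1)}$. The monodromy matrices thus define a representation $V_x=\Bbbk_x^r$, with norms $\lim_x|\cdot|_z^{1/R}$ which are uniformly equivalent on bounded sets. Apply Proposition \ref{WKB} away from the finitely many points of $C$ at which the number of distinct eigenvalues of $b_x$ drops. It shows that these norms form a harmonic norm, and that the forms $-\partial u_k$ are the eigenvalues of $b_x$.

Let $c_x=\lim_xR^{-1}\log\|t\|<\infty$. We claim that $c_x>0$. Otherwise all traces on $V_x$ have absolute value at most one. Enlarge $\Bbbk_x$ so that it is algebraically closed and spherically complete, and semisimplify $V_x$. The trace form is nondegenerate on the algebra spanned by the image of $\pi_1(C)$, so this image is bounded and preserves a norm. Over a spherically complete field that norm is diagonalisable. It is a constant harmonic norm, and Lemma \ref{unique} gives $b_x=0$, a contradiction.

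Raise the absolute value and the norms to the power $1/c_x$. The homomorphism $\mathcal O(M^{\Bet})\to\Bbbk_x$ then induces the seminorm $e^{v_x}$. Do the same for $x'$. If $v_x=v_{x'}$, the two homomorphisms have the same kernel and induce the same absolute value on the fraction field of the quotient. Amalgamate $\Bbbk_x$ and $\Bbbk_{x'}$ over this valued field. Then $V_x$ and $V_{x'}$ have the same character, so $c_x^{-1}\cdot b_x=c_{x'}^{-1}\cdot b_{x'}$ by Lemma \ref{unique}. Both directions lie in $S$, so they are equal.
\end{proof}

A \emph{compactification} is a dense open embedding $\jmath\colon M^{\Bet}\to\ol M$ in a projective variety. Any two are dominated by a third. Each $x\in\mathfrak U$ has a limit in the boundary of $\ol M$. For $A\subset S$ closed, let $Y_A\subset\ol M$ be the Zariski closure of the set of limits of those $x$ with $b_x\in A$.

\begin{lemma}\label{separate}
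Let $A,A'\subset S$ be closed and disjoint. For some compactification, $Y_A$ contains the limit of no $x'$ with $b_{x'}\in A'$.
\end{lemma}
\begin{proof}
Take $x,x'$ with directions in $A,A'$. By Proposition \ref{direction} there are $f$ and a rational number $a/k$, with $k>0$, strictly between $v_x(f)$ and $v_{x'}(f)$. Write $a=a^+-a^-$ with $a^\pm\ge0$. Let $g$ be the tuple of products of $f^k$ with the monomials of degree $\le a^-$ in $t_1,\dots,t_s$, and let $g'$ be the tuple of monomials of degree $\le a^+$. Then $[g:g']$ is a morphism to a projective space, and it extends to some compactification.

An ultrafilter $y$ has its limit in $\{g=0\}$ if $v_y(f)<a/k$, and in the disjoint set $\{g'=0\}$ if $v_y(f)>a/k$. We have found a Zariski closed set which contains the limits of all ultrafilters near $x$, and of none near $x'$. Now use compactness twice, passing to common compactifications. First take a finite intersection of such sets as $x'$ varies, and then a finite union as $x$ varies.
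\end{proof}

\subsection{Weights over the Hitchin base}
Fix a splitting over $\BR$ of the weight filtration of mixed Hodge structures which is functorial and compatible with tensor products, for instance the one given by Deligne's $\delta$ \cite[\S2]{CKS}. Call a complex \emph{conic} if its cohomology sheaves are constant along the orbits of $\BR_{>0}\subset\BC^*$. For a conic $\CF\in\mathcal D^b(\mathrm{MHM}(M^{\Bet}))$, let $K(\CF)=\Hit_*\CF\otimes\BR$ be the direct image of the underlying complex of sheaves.

\begin{proposition}\label{grading}
There is a decomposition $K=\bigoplus_wK_w$ into exact functors with the following properties.
\begin{enumerate}
\item The groups $\HO^n(\Lambda,K_w(\CF))$ and $\HO^n_c(\Lambda,K_w(\CF))$ are the weight $w$ summands of $\HO^n(M^{\Bet},\CF)_{\BR}$ and $\HO^n_c(M^{\Bet},\CF)_{\BR}$.
\item A morphism $\CF\otimes\CF'\to\CF''$ maps $K_w(\CF)\otimes K_{w'}(\CF')$ to $K_{w+w'}(\CF'')$. Tensoring with a pure Hodge structure shifts the grading by its weight.
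\item Verdier duality identifies $K_w(\BD\CF)$ with $\BD K_{-w}(\CF)$.
\item For a cover $q\colon Z\to T$, we have $\mathcal H^1K_w(q_*\BQ_Z)=0$ if $w>2$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $A\subset S$ closed, put
\[
\mathsf P(A)=\operatorname*{colim}_{\ol M}\RG(Y_A,\jmath_*\CF),
\]
an object of the $\infty$-category $\operatorname{Ind}\mathcal D^b(\mathrm{MHS})$. It is contravariant in $A$, and exact and lax monoidal in $\CF$. Its underlying complex is the colimit of $\RG(U\cap M,\CF)$, over all $\ol M$ and all analytic neighbourhoods $U$ of $Y_A$. We compare the sets $U\cap M$ with the sectors
\[
\Omega(A_1,R_1)=\{R>R_1,\ R^{-1}\cdot\Hit\in A_1\}\subset M,
\]
where $A_1$ is an open neighbourhood of $A$.

Each $U\cap M$ contains a sector. Otherwise some ultrafilter with direction in $A$ would contain $M\setminus U$, and its limit would lie in $Y_A\setminus U$. Conversely, given a sector, apply Lemma \ref{separate} to $A$ and $S\setminus A_1$. In the resulting compactification the closure of the complement of the sector misses $Y_A$. So the sector contains some $U\cap M$. Thus the two systems are cofinal in each other. Since $K(\CF)$ is conic, we get
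\[
\mathsf P(A)_{\BR}\simeq\RG(\BR_{>0}\cdot A,K(\CF)),
\]
compatibly with restrictions and products.

Define a presheaf on $\Lambda$ with values in $\operatorname{Ind}\mathcal D^b(\mathrm{MHS})$ as follows. To an open set containing $0$ assign $\RG(M^{\Bet},\CF)$. To any other open set assign $\mathsf P(A)$, where $A$ is the closure of its radial projection to $S$. The underlying real presheaf maps to $K(\CF)$, and the map is an isomorphism on stalks because $K(\CF)$ is conic. Our splitting is an exact tensor functor, so it grades this presheaf. Sheafifying gives the $K_w(\CF)$, and also (2).

The presheaf agrees with $K(\CF)$ on $\Lambda$ and on $\Lambda\setminus0$. The fibre of the restriction map between these two values is $\RG_c(M^{\Bet},\CF)$, since $Y_S$ is the whole boundary. For a conic complex on $\Lambda$ the same fibre computes $\RG_c(\Lambda,-)$. This proves (1).

The trace $K(\BD\BQ_M)\to\BD\BR_\Lambda$ is adjoint to $\HO^0_c(M,\BD\BQ_M)_{\BR}\to\BR$, which comes from a morphism of mixed Hodge structures. By (1) it vanishes on $K_w$ for $w\neq0$. Now (3) follows from (2), applied to $\CF\otimes\BD\CF\to\BD\BQ_M$, and from the properness of $\Hit$.

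For (4) we show that $\HO^1(Y,\jmath_*q_*\BQ_Z)$ has weights at most two for every closed $Y\subset\ol M$. Choose a resolution $\tilde Z$ of $Z^{\Bet}$, and a smooth compactification $\tilde\jmath$ of it over $\ol M$ with simple normal crossing boundary $\bigcup D_k$. Let $\tilde Y$ be the preimage of $Y$. As $Z$ is normal, our group injects into $\HO^1(\tilde Y,\tilde\jmath_*\BQ)$. This is an extension of a subobject of $\bigoplus_k\HO^0(\tilde Y\cap D_k)(-1)$ by $\HO^1(\tilde Y)$, and $\tilde Y$ is projective.
\end{proof}

By Lemma \ref{eta} and parts (1) and (2), cup product with $\eta$ maps $K_w(\CF)$ to $K_{w+4}(\CF)[2]$.

\section{The Dolbeault side}\label{Dolb}
In this section we prove the following.

\begin{theorem}\label{pure}
Let $\CF$ be a paired complex which on both sides is a pure Hodge module of weight $c$. Then $\pH^aK_w(\CF)=0$ unless $w=c+2a$.
\end{theorem}

Let $q\colon Z\to T$ be a cover of dimension $2e$. Unless we say otherwise it has its Dolbeault structure. We also write $\Hit$ for $\Hit\circ q$.

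\subsection{Hamiltonian vector fields}
\begin{lemma}\label{Lagr}
The general fibre of $\Hit\colon Z\to\Hit(Z)$ is Lagrangian.
\end{lemma}
\begin{proof}
It is isotropic; let $f$ be its dimension. Let $\beta\in\HO_c^{4e-2f}(\Hit(Z),\BR)$ be the class of a general point. The unit $\BR_{\Hit(Z)}\to K(q_*\BQ_Z)$ lands in $K_0$, since $1\in\HO^0(Z^{\Bet})$ has weight zero. So $\eta^f\cup\Hit^*\beta\in\HO_c^{4e}(Z^{\Bet})$ has weight $4f$. It is nonzero because $\eta$ is ample, and this group has weight $4e$. Hence $f=e$.
\end{proof}

For $\varphi\in\mathcal O(\Lambda)$ define $\xi_\varphi$ by $\iota_{\xi_\varphi}\sigma=d(\varphi\circ\Hit)$. By normality it is a vector field on $Z$. By Lemma \ref{Lagr} it annihilates all functions pulled back from $\Lambda$, and so the $\xi_\varphi$ commute.

\subsection{Supports}
Let $\kappa\colon\Sigma\hookrightarrow\Lambda$ be an irreducible closed subvariety of $\Hit(Z)$, of dimension $d$. Let $b\in\Sigma$ be general, and let $Y\subset Z$ be the fibre over $b$. For a complex $\CG$ on $Z$ put
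\[
L(\CG)=\im\big(\HO^\bullet(\kappa^!\Hit_*\CG)_b\to\HO^\bullet(\kappa^*\Hit_*\CG)_b\big)\subset\HO^\bullet(Y,\CG).
\]
This is a module over $\HO^\bullet(Y)$, and is additive in $\CG$. Suppose that $\CG$ is pure. By the decomposition theorem and the support conditions for intermediate extensions, $L(\CG)$ is the stalk at $b$ of the sum of the simple summands of $\Hit_*\CG$ with support $\Sigma$.

Put $L=L(\IC_Z[2e])=\bigoplus_aL_a$, where $L_a$ is the part coming from $\pH^a$. It lies in cohomological degree $a-d$, and Verdier duality pairs it perfectly with $L_{-a}$.

\begin{lemma}\label{amplitude}
We have $L_a=0$ for $|a|>d$. The form $\langle\eta^dy,y'\rangle$ is definite on $L_{-d}\otimes\BR$.
\end{lemma}
\begin{proof}
For $k>0$, the closure of the support of $\mathcal H^k\IC_Z$ has dimension less than $2e-k$, and its image in $M$ is bialgebraic. By Lemma \ref{bialg} it meets $Y$ in a set of real dimension less than $2e-k$. So $\HO^m(Y,\IC_Z)$ vanishes for $m>2e$, and is a quotient of $\HO^{2e}(Y)$ for $m=2e$. Thus $L_a=0$ for $a>d$, hence for $a<-d$, and $L_d$ has Dolbeault Hodge type $(e,e)$. By relative hard Lefschetz, $L_{-d}$ is primitive and has type $(e-d,e-d)$. By the relative Hodge--Riemann relations \cite{Sa,dCMi} the form polarises $L_{-d}$ up to sign. So it is definite.
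\end{proof}

\begin{proposition}\label{free}
The space $L$ is generated by $L_{-d}$ under cup product with $\HO^1(Y)$.
\end{proposition}
\begin{proof}
We use complex coefficients. Let $\varpi\colon\tilde Z\to Z$ be the functorial resolution, followed, if $\Sigma\ne\Hit(Z)$, by the functorial principalisation of the ideal of $\Sigma$. The reduced preimage $D$ of $\Sigma$ is then $\tilde Z$ or a simple normal crossing divisor. Since $b$ is general, all intersections of components of $D$ are smooth over $\Sigma$ near $b$. Let $\tilde Y=\bigcup Y_k$ be the fibre of $D$ over $b$, with its smooth irreducible components.

Choose $\varphi_1,\dots,\varphi_d\in\mathcal O(\Lambda)$ which restrict to coordinates on $\Sigma$ centred at $b$. Their vector fields $\xi_1,\dots,\xi_d$ preserve the ideal of $\Sigma$. So they lift to $\tilde Z$, and are tangent to the $Y_k$ and to their intersections. The forms $\iota_{\xi_l}\sigma=d\varphi_l$ are linearly independent at every point of $\tilde Y$. Hence so are the $\xi_l$.

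\emph{Contractions.} If $D=\tilde Z$, then $L(\varpi_*\BC)=\bigoplus\HO^\bullet(Y_k)$. Otherwise $\tilde Y$ is a simple normal crossing divisor in the slice $Z'=\{\varphi_1=\dots=\varphi_d=0\}\subset\tilde Z$, which is smooth near $\tilde Y$. In that case $L(\varpi_*\BC)$ is the image of $\HO^m_{\tilde Y}(Z')\to\HO^m(\tilde Y)$, summed over $m$. The source has weights $\ge m$, and its weight $m$ part is the image of $\bigoplus\HO^{m-2}(Y_k)$. The target has weights $\le m$, and its weight $m$ quotient embeds in $\bigoplus\HO^m(Y_k)$ \cite{De}. By strictness, restriction identifies $L(\varpi_*\BC)$ with the image of
\[
\mu\colon\bigoplus\HO^{\bullet-2}(Y_k)\to\bigoplus\HO^\bullet(Y_k).
\]
The diagonal entries of $\mu$ are the first Chern classes of the normal bundles. The other entries are restriction to $Y_k\cap Y_{k'}$ followed by the Gysin map.

Contraction with $\xi_l$ gives an odd derivation $\iota_l$ of $\HO^\bullet(Y_k)=\bigoplus\HO^\bullet(Y_k,\Omega^\bullet)$, of Hodge type $(-1,0)$. It commutes with the restriction maps, and so by Poincar\'e duality with the Gysin maps. For a line bundle, $\iota_lc_1\in\HO^1(\mathcal O)$ is the obstruction to lifting $\xi_l$, so it vanishes for the normal bundles. Thus $\iota_l$ commutes with $\mu$. In both cases, then, the $\iota_l$ and their complex conjugates act on $L(\varpi_*\BC)$.

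\emph{Classes of degree one.} Let $\omega$ be a K\"ahler form representing an ample line bundle on $\tilde Z$. Let $\xi\neq0$ be a linear combination of the $\xi_l$. On $Y_k$ the class of $\iota_\xi\omega$ is represented by $\ol{\alpha_\xi}$, for a holomorphic one-form $\alpha_\xi$. This form is nonzero. Otherwise $\xi$ would lift to an ample line bundle, and so would have a zero by Borel's fixed point theorem. The constant $\alpha_\xi(\xi)$ is a nonzero multiple of
\[
\int_{Y_k}\alpha_\xi\wedge\iota_\xi\omega\wedge\omega^{\dim Y_k-1}=\int_{Y_k}\alpha_\xi\wedge\ol{\alpha_\xi}\wedge\omega^{\dim Y_k-1}\neq0 .
\]
So the matrix $\big(\alpha_{\xi_l}(\xi_{l'})\big)$ is invertible.

The forms $\alpha_\xi$ agree on the intersections $Y_k\cap Y_{k'}$. Hence this matrix is constant on each connected component of $\tilde Y$. The forms also come from $\HO^1(\tilde Y)$, since the Mayer--Vietoris spectral sequence degenerates at $E_2$. Moreover $\HO^1(\tilde Y)=\HO^1(Y)$: the variety $Z$ has rational singularities, so $R^0\varpi_*\BC=\BC$ and $R^1\varpi_*\BC=0$. After a linear change on each connected component, and after including complex conjugates, we obtain classes $\alpha_1,\dots,\alpha_{2d}\in\HO^1(Y)$ and operators $\iota_1,\dots,\iota_{2d}$ on $L(\varpi_*\BC)$ with
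\[
\iota_l\alpha_{l'}+\alpha_{l'}\iota_l=\delta_{ll'} .
\]

\emph{Freeness.} A finite-dimensional module $V$ over the exterior algebra on the $\alpha_l$ which admits such operators is free. Indeed $\ker\alpha_1=\im\alpha_1$, so $\dim V=2\dim V/\alpha_1V$. The quotient is free over the algebra on the remaining generators, by induction. Lifts of its generators generate $V$, and do so freely by counting dimensions.

Since $\IC_Z$ is a summand of $\varpi_*\BQ$, the module $L$ is a summand of a free module over a local algebra. So it is free, on homogeneous generators. By Lemma \ref{amplitude} it lies in degrees $[-2d,0]$. Therefore all its generators have degree $-2d$.
\end{proof}

\begin{proposition}\label{ICcase}
The conclusion of Theorem \ref{pure} holds for $q_*\IC_Z[2e]$, with $c=2e$.
\end{proposition}
\begin{proof}
Each $K_w$ is a summand of $\Hit_*\IC_Z[2e]\otimes\BR$. So for each support $\Sigma$ the spaces $L_a\otimes\BR$ are graded by Betti weight, and we must show that $L_a$ has weight $2e+2a$. By Proposition \ref{grading}(3), duality pairs weight $w$ with weight $4e-w$.

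Let $y\ne0$ be a real element of $L_{-d}$ of weight $w$. Then $\eta^dy$ has weight $w+4d$, and $\langle\eta^dy,y\rangle\ne0$ by Lemma \ref{amplitude}. Hence $w=2e-2d$. By Proposition \ref{grading}(2) and (4), cup product with $\HO^1(Y)$ raises weights by at most two. Proposition \ref{free} now shows that $L_a$ has weights at most $2e+2a$. The same bound for $L_{-a}$ gives the opposite inequality, by duality.
\end{proof}

\subsection{Finite monodromy}
\begin{lemma}\label{finite}
Let $\mathcal V$ be a polarisable variation of Hodge structure on $(T^\circ)^{\Dol}$ whose monodromy preserves a lattice. Then its monodromy is finite.
\end{lemma}
\begin{proof}
We may assume that $e>0$. A quasiprojective variety with canonical singularities has a finite cover, \'etale in codimension one, whose \'etale fundamental group equals that of its smooth locus \cite[Thm.~1.5]{GKP}. Finitely generated linear groups are residually finite. So we can choose a cover $Z$ of $T$ to which the local system $\mathcal V$ extends. The variation then extends to the resolution $\tilde Z$ \cite{Gr}, and is constant on the fibres of $\tilde Z\to Z$, where it has trivial monodromy. We get a continuous period map $\Pi$ from $Z$ to the Hausdorff quotient of a period domain by a discrete group.

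Every polarised variation on $\BC$ is constant \cite{Gr}. The action of $\BC^*$ on $T$ lifts to an action of a finite cover of $\BC^*$ on $Z$, and so $\Pi$ is invariant under this action. A component of a general fibre of $\tilde Z\to\Hit(Z)$ is a complex torus, since $e$ commuting vector fields $\xi_\varphi$ trivialise its tangent bundle. So $\Pi$ is constant on the image $A\subset Z$ of this component, and hence on the closure of $\BC^*\cdot A$.

This closure is irreducible of dimension $e+1$, and maps properly onto a curve through $0\in\Lambda$. Its fibre over $0$ has dimension $e$. By Lemma \ref{bialg} it therefore contains one of the finitely many irreducible components of $\Hit^{-1}(0)\subset Z$. So $\Pi$ takes finitely many values on a dense set, and is constant. The monodromy is then discrete and lies in a compact group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pure}]
The decomposition by strict support is the same on both sides. So we may assume that $\CF$ has strict support $T$, which is irreducible, bialgebraic and $\BC^*$-stable. Then $\CF$ is the intermediate extension of a local system defined outside a proper bialgebraic subset. That subset has codimension at least two, so the local system extends to $T^\circ$. By Lemma \ref{finite} it becomes trivial on a cover $Z$.

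By the theorem of the fixed part, the corresponding variation on $(Z^\circ)^{\Bet}$ is a constant Hodge structure $V_0$, of weight $c-2e$. So on the Betti side $\CF$ is a summand of $q_*\IC_Z[2e]\otimes V_0$. Now apply Propositions \ref{ICcase} and \ref{grading}(2).
\end{proof}

\section{Nonabelian Hodge theory for stacks and the P=W identities}\label{final}
\subsection{Mixed coefficients}\label{mixed_sec}
For a paired complex $\CF$, the group $\HO^n(\CF)=\HO^n(M,\CF)$ carries the four filtrations of the introduction.

\begin{theorem}\label{mixed}
If $\CF$ is admissible, the four filtrations of $\HO^n(\CF)$ have a simultaneous splitting which satisfies \eqref{main}.
\end{theorem}
\begin{proof}
Finitely many filtrations split simultaneously exactly when they generate a distributive lattice. The dimensions of the summands are then determined by the dimensions of the intersections. So we may extend scalars to $\BR$. For $J\gg0$, replacing $\CF$ by $\pt^{\le J}\CF$ changes neither $\HO^n$ nor its filtrations. By Lemma \ref{trunc} and its proof, we may thus assume that $\CF$ and the $\CF_{\le\nu}$ are bounded.

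Put $\CP^i(\CF)=\pH^iK(\CF)$. It is graded by Proposition \ref{grading}, and we indicate graded parts by a subscript $w$. It also has a weight filtration $W$, coming from the Dolbeault side. The grading of $\HO^n(\CF)$ splits $W^{\Bet}$, and $\FH$ and $\FL$ are filtrations by graded subspaces.

\emph{Step 1: the Dolbeault weight filtrations are graded.} The proper map $\Hit$ preserves upper and lower bounds on weights. So does $\RG(\Lambda,-)$ on conic complexes, because it is both a direct image and the restriction to $0$. It follows that
\[
W_{i+\nu}\CP^i(\CF)=\im\CP^i(\CF_{\le\nu}),\qquad W^{\Dol}_{n+\nu}\HO^n(\CF)=\im\HO^n(\CF_{\le\nu}).
\]
These images are graded, since $\CF_{\le\nu}\to\CF$ is also a morphism on the Betti side.

\emph{Step 2.} We claim that
\begin{equation}\label{local}
\Gr^W_{i+\nu}\CP^i(\CF)_w\ne0\quad\Longrightarrow\quad\pH^{2i+\nu-w}(\CF)\ne0 .
\end{equation}
First let $\CF=\CG[-j]$, with $\CG$ a pure module of weight $c$ on both sides. Nonvanishing forces $\nu=c-j$ by purity, and $w=c+2(i-j)$ by Theorem \ref{pure}. So $2i+\nu-w=j$, as required.

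By Lemma \ref{trunc}, a general $\CF$ is built from the objects $(\Gr^W_c\pH^j\CF)[-j]$ by triangles of admissible complexes. The resulting exact sequences of the $\CP^i$ are graded, and underlie exact sequences of mixed Hodge modules. By strictness and Step 1 they remain exact after applying $\Gr^W_{i+\nu}(-)_w$. This proves \eqref{local}.

\emph{Step 3.} The perverse spectral sequence exhibits $\Gr^{\FH}_i\HO^n(\CF)$ as a subquotient of $\HO^{n-i}(\Lambda,\CP^i)$, both as a graded space and as a Dolbeault mixed Hodge structure. As in Step 1, the weight filtration on the latter group is given by
\[
W_{n+\nu}\HO^{n-i}(\Lambda,\CP^i)=\im\HO^{n-i}(\Lambda,W_{i+\nu}\CP^i).
\]
So its piece $\Gr^W_{n+\nu}$ is a graded subquotient of $\HO^{n-i}(\Lambda,\Gr^W_{i+\nu}\CP^i)$. Hence \eqref{local} gives
\begin{equation}\label{global}
\Gr^{\FH}_i\Gr^{W^{\Dol}}_{n+\nu}\HO^n(\CF)_w\ne0\quad\Longrightarrow\quad\pH^{2i+\nu-w}(\CF)\ne0 .
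\end{equation}

\emph{Step 4.} Fix $w$, and define a subspace, functorial in $\CF$, by
\[
V_j(\CF)=\sum_{2i+\nu-w\le j}\FH^i\cap W^{\Dol}_{n+\nu}\cap\HO^n(\CF)_w .
\]
Any two filtrations split simultaneously. Choose such a splitting of $\FH$ and $W^{\Dol}$ on $\HO^n(\CF)_w$. Then $V_j(\CF)$ is the sum of the summands with $2i+\nu-w\le j$. Apply \eqref{global} to the two admissible truncations of $\CF$. It gives
\[
V_j(\pt^{\le j}\CF)=\HO^n(\pt^{\le j}\CF)_w,\qquad V_j(\pt^{>j}\CF)=0 .
\]
The first equality shows that $\FL^j\HO^n(\CF)_w\subset V_j(\CF)$. The second shows that $V_j(\CF)$ lies in the kernel of the map to $\HO^n(\pt^{>j}\CF)$, and this kernel is $\FL^j$. So the chosen splitting also splits $\FL$, with $j=2i+\nu-w$. With $v=n+\nu$, this is \eqref{main}.
\end{proof}

\subsection{The nonabelian Hodge isomorphism}
We return to general $X$ and $G$. Choose a faithful representation $G\to\GL_r$. By the Lefschetz hyperplane theorem, choose a smooth curve $C\subset X$ such that $\pi_1(C)\to\pi_1(X)$ is surjective. Restriction defines a map $\phi\colon\Msp\to M$ which is algebraic for both structures and $\BC^*$-equivariant. It commutes with the homeomorphisms, since harmonic bundles restrict to harmonic bundles. It is finite on the Betti side \cite{Vi}. So it is proper with finite fibres, and is finite on the Dolbeault side too. Thus $\phi_*$ preserves weights and perverse degrees, and the four filtrations may be computed from $\phi_*\CF$.

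\begin{proposition}\label{NAH}
For each complex $\CF$ in \eqref{six}, the Betti and Dolbeault versions of the underlying complex of sheaves are canonically isomorphic. With this isomorphism, $\phi_*\CF$ is an admissible paired complex.
\end{proposition}
\begin{proof}
We treat the stacks. For the coarse spaces the argument is the same, with $\JH_*$ omitted.

\emph{Weight truncations.} Let $\Mst$ be any of our stacks. Carry out Deligne's construction of a smooth proper hypercover \cite[\S6.2]{De}, taking at each stage the functorial resolution of the reduced coskeleton. We obtain smooth stacks with projective maps $\varpi_l\colon\Mst_l\to\Mst$. For $k\ge0$ let $\mathcal A_k$ be the $k$th partial totalisation of $\varpi_{\bullet,*}\BQ$, and form the triangle
\[
\mathcal B_k\to\BQ_{\Mst}\to\mathcal A_k .
\]
The complex $\mathcal A_k$ is an iterated extension of summands of the $\varpi_{l,*}\BQ[-l]$ with $l\le k$. So it has weights $\ge-k$. By cohomological descent, the stalk of $\mathcal B_k$ at $y$ is computed by a spectral sequence whose terms are summands of $\HO^m(\varpi_l^{-1}(y))$, placed in degree $m+l$, for $l>k$. These have weights $\le m$. So $\mathcal B_k$ has weights $\le-k-1$.

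Thus $\mathcal B_k\to\BQ$ is a weight truncation at $\nu=-k-1$, and dually $\BD\mathcal A_k\to\BD\BQ$ is one at $\nu=k$. All other truncations are trivial, since $\BQ$ has weights $\le0$, $\BD\BQ$ has weights $\ge0$, and $\IC$ is pure. Kinjo proves that direct image to the good moduli space of a finite type stack with affine diagonal preserves pure complexes and their weights \cite[Thm.~1.1]{Ki}. So these maps remain weight truncations after applying $\JH_*$.

\emph{Comparison.} At the level of sheaves, all these complexes and maps are compatible with analytic isomorphisms. They are also compatible with products by $\BA^1$, provided that we shift the duals by $[-2]$. Form them on $\Mst^{\Hod}$, with this shift, and apply $\JH_*$. By Lemma \ref{product} the results restrict to the Dolbeault complexes and maps at $\lambda=0$, and to the Betti ones at $\lambda=1$. By the same lemma they are locally constant along every preferred section.

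Pull back along the map $\Msp\times[0,1]\to\Msp^{\Hod}$ given by $(x,\lambda)\mapsto s_x(\lambda)$. Pullback from $\Msp$ to $\Msp\times[0,1]$ is an equivalence onto the category of bounded below complexes which are locally constant on each interval $\{x\}\times[0,1]$ \cite[Prop.~2.7.8]{KS}. So the restrictions to the two ends are canonically isomorphic, compatibly with the truncation maps.

Finally, the Dolbeault complexes are $\BC^*$-equivariant. They are summands of the rationalisations of constructible complexes with integer coefficients; for $\IC$ use $\varpi_{0,*}\BZ$. So their constituents preserve lattices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Define $\Upsilon$ by taking global sections of the isomorphism in Proposition \ref{NAH}. It does not depend on $C$ or on the faithful representation. It respects $\FL$, since the perverse truncations of $\phi_*\CF$ are the same for both structures. Now apply Theorem \ref{mixed}.
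\end{proof}

\subsection{\texorpdfstring{PS=WS $\Leftrightarrow$ purity}{PS=WS and purity}}
\begin{proof}[Proof of Theorem \ref{ThmB}]
(1) Choose a basis of $\HO^n$ adapted to the decomposition of Theorem \ref{ThmA}. Since $\BD\BQ$ has weights $\ge0$, every basis vector has $v\ge n$. If $v=n$ throughout, then $2i=w+j$ throughout, and both identities follow.

Conversely, suppose that some isomorphism respecting $\FL$ satisfies \eqref{PSWS}. Comparing dimensions shows that the integers $i$ and $\lceil(w+j)/2\rceil$ have the same sum over the basis. By \eqref{main} the second exceeds the first by $\lceil(v-n)/2\rceil\ge0$. So $v=n$ throughout.

(2) For a curve and $G=\GL_r$, the Borel--Moore homology of $\Mst^{\Dol}$ is pure by \cite{Da2}; see \cite[Thm.~5.1]{Da}. So (1) applies. Conjecture $\mathrm B^0$ of \cite{Da} is the case of \eqref{PSWS} given by the lowest step of $\FL$.

(3) Let $\Gamma$ be the quaternion group of order eight, and let $\rho$ be its two-dimensional irreducible representation. Then $\End\rho$ has a basis $1,\mathbf i,\mathbf j,\mathbf k$, on which $\Gamma$ acts by the characters $1,\chi_1,\chi_2,\chi_1\chi_2$, and $[\mathbf i,\mathbf j]=2\mathbf k$. Let $E$ be an elliptic curve, and let $\Gamma$ act on $E\times E$ by the signs $(\chi_1,\chi_2)$. By Serre's construction there is a simply connected smooth projective variety $X_0$ on which $\Gamma$ acts freely. Let $X$ be a smooth surface in $(E\times E\times X_0)/\Gamma$ cut out by ample divisors. Then $\pi_1(X)=(\BZ^2\oplus\BZ^2)\rtimes\Gamma$.

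The representations whose restriction to $\Gamma$ is isomorphic to $\rho$ form an open and closed subset $\Msp'\subset\Msp$. They are irreducible, so the stack is a $\BC^*$-gerbe over $\Msp'$. Let $x\in\Msp'$ be the representation which factors through $\Gamma$. For a representation near $x$, conjugate so that its restriction to $\Gamma$ equals $\rho$, and take logarithms on the two lattices. Equivariance forces these to be $a\,\mathbf i$ and $a'\mathbf j$, with $a,a'\in\operatorname{Hom}(\BZ^2,\BC)$. They commute exactly when $a=0$ or $a'=0$. So near $x$ the space $\Msp'$ consists of two planes meeting at a point.

Hence $\HO_1(\Msp',\Msp'\setminus x)\cong\BQ$ is the reduced $\HO_0$ of the link of $x$. It has weight zero for either algebraic structure. The irreducible components through $x$ of the affine variety $(\Msp')^{\Bet}$ are noncompact, and remain connected when $x$ is removed. So there is a proper path $\BR\to\Msp'$ which passes through $x$ exactly once, from one plane to the other. Therefore $\HO_1^{\mathrm{BM}}(\Msp')\to\HO_1(\Msp',\Msp'\setminus x)$ is nonzero, and the Dolbeault structure on $\HO^{\mathrm{BM}}_1(\Msp')$ is not pure of weight $-1$. Apply Leray--Hirsch to the gerbe, using the determinant of the universal bundle at a point of $X$. It shows that $\HO^{\mathrm{BM}}_1(\Msp')(-1)$ is a summand of $\HO^1_{\Dol}=\HO^{\mathrm{BM}}_{-1}(\Mst^{\Dol})$. This group is thus not pure of weight one, and \eqref{PSWS} fails by (1).
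\end{proof}

\appendix
\section{Harmonic bundles of large energy on a disc}
We prove the estimate used in Proposition \ref{direction}. The method is that of \cite{Mo}; see also \cite{SS}.

Consider a family of rank $r$ harmonic bundles on a neighbourhood of a closed disc centred at $0$. Write $f\,dz$ for the Higgs field and $\nabla$ for the Chern connection, so that the flat connection is $D=\nabla+f\,dz+f^\dagger d\bar z$. Let $R$ be a parameter tending to infinity along a filter. Assume that the characteristic polynomial of $f/R$ converges uniformly to $\prod_{k=1}^r(y-\lambda_k(z))$, where the $\lambda_k$ are holomorphic, and any two are either identical or nowhere equal.

\begin{proposition}\label{WKB}
On a fixed smaller disc there are $D$-flat frames $e_1,\dots,e_r$ such that, uniformly in $z$ and in $a\in\BC^r\setminus0$,
\[
\log\Big|\sum a_ke_k(z)\Big|=\max_k\Big(\log|a_k|-2R\operatorname{Re}\int_0^z\lambda_k\,dz\Big)+o(R).
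\]
\end{proposition}
\begin{proof}
We shrink the disc finitely many times. Call a quantity \emph{small} if it is $O(e^{-\epsilon R})$ for some $\epsilon>0$. The main estimate gives $|f|=O(R)$. For a holomorphic endomorphism $s$ commuting with $f$, Hitchin's equation gives
\begin{equation}\label{Bochner}
\partial_z\partial_{\bar z}|s|^2=|\nabla_zs|^2+|[f^\dagger,s]|^2,
\end{equation}
where we use the Hilbert--Schmidt norm.

For each distinct $\lambda$ among the $\lambda_k$, let $P=P_\lambda$ be the spectral projector of $f/R$ for the eigenvalues near $\lambda$. It is holomorphic, and is bounded by Cauchy's formula. Put
\[
u=|P|^2-\operatorname{rk}P=\tfrac12|P-P^\dagger|^2 .
\]
Writing $P$ in blocks for $\im P\oplus(\im P)^\perp$ gives $|[P,P^\dagger]|^2\ge2u$. The spectra of $f/R$ on $\im P$ and $\ker P$ are uniformly separated, so $\operatorname{ad}(f/R)$ is uniformly bounded below on the image of $\operatorname{ad}P$. Hence
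\[
R\,|[P,P^\dagger]|=O(|[f,P^\dagger]|)=O(|[f^\dagger,P]|).
\]
By \eqref{Bochner}, $\partial_z\partial_{\bar z}u\ge cR^2u$ for a constant $c>0$. Since $u$ is bounded, the maximum principle shows that it is small.

It follows that $[f^\dagger,P]=[f^\dagger,P-P^\dagger]$ is small, and so is $\nabla_{\bar z}\nabla_zP=[f,[f^\dagger,P]]$. Integrating \eqref{Bochner} against a cutoff function shows that $\nabla_zP$ is small in $L^2$. Rescale discs of radius $1/R$ to unit size. The curvature is then bounded, and so is the connection matrix in a radial gauge. The interior estimate for $\bar\partial$ shows that $\nabla_zP$ is small pointwise. Thus $DP$ is small.

Next put $g=f-R\sum_\lambda\lambda P_\lambda$. It is holomorphic, commutes with $f$, has norm $O(R)$, and has eigenvalues $o(R)$. The difference $[f^\dagger,g]-[g^\dagger,g]$ is small. Integrating \eqref{Bochner} against a cutoff function gives $\int|[g^\dagger,g]|^2=O(R^2)$. So $g/R$ is bounded, its eigenvalues tend to zero, and its commutator with its adjoint tends to zero in $L^2$. A normal nilpotent matrix is zero, so $g/R\to0$ in measure, and hence in $L^2$. Since $|g|^2$ is subharmonic, $|g|=o(R)$ uniformly.

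Let $P'_\lambda$ be the $D$-flat projector which equals $P_\lambda$ at $0$. Parallel transport over a distance $\delta$ has norm $e^{O(\delta R)}$, and $DP_\lambda$ is small. So $P'_\lambda-P_\lambda$ is small on a disc of sufficiently small fixed radius. A flat section $e$ of $\im P'_\lambda$ therefore satisfies $|fe-R\lambda e|=o(R)|e|$, and
\[
d\log|e|=-2\operatorname{Re}\Big(\frac{\langle fe,e\rangle}{|e|^2}\,dz\Big)=-2R\operatorname{Re}(\lambda\,dz)+o(R).
\]
Choose flat frames of the bundles $\im P'_\lambda$ which are orthonormal at $0$. The $P'_\lambda$ are bounded and sum to the identity, so the estimate follows by integration.
\end{proof}

\begin{thebibliography}{dCHM}
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Be]{Be} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).
\bibitem[BM]{BM} E. Bierstone, P. Milman, \emph{Invariant solutions of analytic equations}, Enseign. Math. 25 (1979).
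\bibitem[Bo+]{Nil} B. Bolognese, C. Felisetti, A. Gross, A. K\"uronya, G. Nam, M. Ulirsch, \emph{P=W conjectures for varieties with nilpotent fundamental group}, arXiv:2611.21437.
\bibitem[CH]{CH} J. Chen, S. He, \emph{On the non-Archimedean Hitchin map for $\mathrm{SL}_2(F)$}, arXiv:2511.03469.
\bibitem[CKS]{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).
\bibitem[CL]{CL} J. Carrell, D. Lieberman, \emph{Holomorphic vector fields and Kaehler manifolds}, Invent. Math. 21 (1973).
\bibitem[Da1]{Da} B. Davison, \emph{Nonabelian Hodge theory for stacks and a stacky P=W conjecture}, arXiv:2112.10830.
\bibitem[Da2]{Da2} B. Davison, \emph{Purity and 2-Calabi--Yau categories}, Invent. Math. 238 (2024).
\bibitem[dCHM]{dCHM} M. de Cataldo, T. Hausel, L. Migliorini, \emph{Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$}, Ann. of Math. 175 (2012).
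\bibitem[dCMa]{dCM} M. de Cataldo, D. Maulik, \emph{The perverse filtration for the Hitchin fibration is locally constant}, Pure Appl. Math. Q. 16 (2020).
\bibitem[dCMi]{dCMi} M. de Cataldo, L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem[DHS]{DHSM} B. Davison, L. Hennecart, S. Schlegel Mejia, \emph{BPS Lie algebras for totally negative 2-Calabi--Yau categories and nonabelian Hodge theory for stacks}, arXiv:2212.07668.
\bibitem[DM]{DM} Y. Deng, C. Mese, \emph{Existence and unicity of pluriharmonic maps to Euclidean buildings and applications}, arXiv:2410.07871.
\bibitem[FM]{FM} C. Felisetti, M. Mauri, \emph{P=W conjectures for character varieties with symplectic resolution}, J. \'Ec. polytech. Math. 9 (2022).
\bibitem[GKP]{GKP} D. Greb, S. Kebekus, T. Peternell, \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties}, Duke Math. J. 165 (2016).
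\bibitem[Gr]{Gr} P. Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES 38 (1970).
\bibitem[He]{He} L. Hennecart, \emph{Nonabelian Hodge isomorphisms for stacks and cohomological Hall algebras}, arXiv:2307.09920.
\bibitem[HMMS]{HMMS} T. Hausel, A. Mellit, A. Minets, O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429.
\bibitem[HS]{HS} P. Huang, T. Su, \emph{The geometric P=W conjecture for rank two character varieties}, arXiv:2612.03158.
\bibitem[Ki]{Ki} T. Kinjo, \emph{Decomposition theorem for good moduli morphisms}, arXiv:2407.06160.
\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton University Press, 2007.
\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
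\bibitem[Mo]{Mo} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).
\bibitem[MS]{MS} D. Maulik, J. Shen, \emph{The $P=W$ conjecture for $\mathrm{GL}_n$}, Ann. of Math. 200 (2024).
\bibitem[MSY]{MSY} D. Maulik, J. Shen, Q. Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025).
\bibitem[Ng]{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Ri]{Rim} D. S. Rim, \emph{Equivariant $G$-structure on versal deformations}, Trans. Amer. Math. Soc. 257 (1980).
\bibitem[Sa]{Sa} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988); \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[Sh]{Sh} V. Shende, \emph{The weights of the tautological classes of character varieties}, Int. Math. Res. Not. (2017).
\bibitem[Si92]{Si92} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
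\bibitem[Si94]{Si94} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79, 80 (1994).
\bibitem[Si97]{Si97} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, arXiv:alg-geom/9604005.
\bibitem[SS]{SS} N. Sagman, P. Smillie, \emph{Local asymptotics for Hitchin's equations and high energy harmonic maps}, arXiv:2502.01395.
\bibitem[Su]{Su} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.
\bibitem[Te]{Te} M. Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012).
\bibitem[Ti]{Ti} A. Tirelli, \emph{Symplectic resolutions for Higgs moduli spaces}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem[Tu]{Tu} S. Tubach, \emph{Mixed Hodge modules on stacks}, arXiv:2407.02256.
\bibitem[Vi]{Vi} E. B. Vinberg, \emph{On invariants of a set of matrices}, J. Lie Theory 6 (1996).
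\end{thebibliography}

\end{document}
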